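\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Osgood's condition is sharp for Vlasov-Poisson]{Osgood's condition is sharp for the Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that bounded, nonnegative, finite energy weak solutions of the three-dimensional Vlasov-Poisson system are not unique, for either sign of the interaction. We construct an initial datum with a continuum of solutions. All of them are renormalized, conserve energy, and have finite velocity moments of every order. Their densities can be placed in any Yudovich space that violates the Osgood condition for second order equations. This condition, which was known to be sufficient for uniqueness, is therefore also necessary.
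\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
There are two classical ways to weaken the Lipschitz assumption in the uniqueness theory of the transport equation. One may ask for an Osgood modulus of continuity, or for a derivative in \(L^p\), as DiPerna and Lions did in~\cite{DL}; see~\cite{Amb} for \(BV\) fields. De Philippis and Franchi~\cite{DF} recently proved that the two can be combined: an Osgood condition in the \(L^p\) sense already gives uniqueness of bounded solutions. Colombo and Kumar~\cite{CK} showed that the Osgood condition is sharp for integrable solutions.

These results concern a given vector field. In kinetic theory, one of the main applications, the field is generated by the solution. The basic example is the Vlasov-Poisson system
\begin{equation}\label{VP}\tag{VP}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\
E=\kappa K*\rho,\qquad \rho=\int_{\R^3}f\,dv,\\
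f(0,\cdot)=f_0,
\end{cases}
\end{equation}
where \((x,v)\in\R^3\times\R^3\) and \(K(x)=x/(4\pi|x|^3)\). The sign is \(\kappa=1\) for plasmas and \(\kappa=-1\) for gravitation.

Arsen'ev~\cite{Ars} constructed global weak solutions for bounded, integrable data of finite energy. Lions and Perthame~\cite{LP} proved that higher velocity moments propagate. If all of them are finite, then \(E\in W^{1,p}\) for every large \(p\), and the linear theory shows that \(f\) is transported by the Regular Lagrangian Flow of \((v,E)\); see~\cite{ACF} for a much more general result. This does not say that \(f_0\) determines \(f\). To our knowledge the uniqueness of these solutions has remained open. Non-uniqueness is known for measure solutions in one dimension~\cite{MMZ}.

The main uniqueness criteria require much more of the density. Loeper~\cite{Loe} treated bounded \(\rho\), and Miot~\cite{Mio} allowed \(\|\rho\|_{L^p}\lesssim p\); see also~\cite{HM}. For a nondecreasing \(\Theta:[1,\infty)\to[1,\infty)\), define the Yudovich norm
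\[
\|\rho\|_{Y^\Theta}:=\sup_{p\geq1}\frac{\|\rho\|_{L^p(\R^3)}}{\Theta(p)}.
\]
Crippa, Inversi, Saffirio and Stefani~\cite{CISS} extended Miot's theorem, under a concavity assumption, to densities in \(Y^\Theta\) with
\begin{equation}\label{osgood}
\int_1^\infty\frac{dp}{\sqrt{p\,\Theta(p)}}=+\infty.
\end{equation}
The field of such a density has modulus of continuity \(\varpi(d)=d|\log d|\Theta(|\log d|)\). Condition~\eqref{osgood} says that \(\sqrt{d\,\varpi(d)}\) is an Osgood modulus, which is the form that Osgood's condition takes for Newton's equation. The question is whether this pointwise condition is really needed, or whether integral bounds on \(\nabla E\) can replace it as they do in the linear theory.

\subsection{Main results}
We show that it is needed. By a \emph{bounded solution} of~\eqref{VP} we mean a nonnegative, weakly continuous distributional solution \(f\in L^\infty([0,T];L^1\cap L^\infty(\R^6))\).

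\begin{thm}\label{thm:main}
Let \(\kappa=\pm1\) and \(T>0\), and let \(\Theta:[1,\infty)\to[1,\infty)\) be a nondecreasing function that violates~\eqref{osgood}. There is a nonnegative \(f_0\in L^1\cap L^\infty(\R^6)\) for which~\eqref{VP} has a continuum of bounded solutions on \([0,T]\), any two of which differ at arbitrarily small times. Each of them satisfies
\begin{equation}\label{eq:bounds}
\sup_{t\leq T}\|\rho(t)\|_{Y^\Theta}<\infty,
\qquad
\sup_{t\leq T}\int_{\R^6}\exp\Bigl(\frac{|v|^3}{\log^7(2+|v|)}\Bigr)f(t)\,dx\,dv<\infty.
\end{equation}
Each is renormalized, is transported by the Regular Lagrangian Flow of \((v,E)\), and conserves the energy \(\frac12\int|v|^2f+\frac\kappa2\int|E|^2\).
\end{thm}

There is no external force or source. For instance one may take \(\Theta(p)=p\log^{2+\gamma}(e+p)\) with any \(\gamma>0\), whereas \(\gamma=0\) gives uniqueness. In particular, uniqueness fails in the classes of Arsen'ev and of Lions and Perthame.

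The moment bound is also nearly optimal. By~\cite{Mio}, bounded data with \(\int e^{c|v|^3}f_0<\infty\) for some \(c>0\) generate solutions in Miot's uniqueness class, while~\eqref{eq:bounds} gives \(\int e^{|v|^\alpha}f_0<\infty\) for all \(\alpha<3\).

Together with the known uniqueness argument, Theorem~\ref{thm:main} identifies the exact threshold.

\begin{thm}\label{thm:iff}
Let \(\kappa=\pm1\) and \(T>0\), and let \(\Theta:[1,\infty)\to[1,\infty)\) be nondecreasing. Bounded solutions of~\eqref{VP} with \(\sup_{t\leq T}\|\rho(t)\|_{Y^\Theta}<\infty\) are determined by their initial data if and only if~\eqref{osgood} holds.
\end{thm}

Only the necessity is new. We recall the short proof of sufficiency, which is that of~\cite{Mio,CISS}, to show that it needs no regularity of \(\Theta\).

\subsection{Ideas of the proof}
A perturbation will travel from infinitely small scales to a fixed scale in finite time. This picture goes back to Lorenz~\cite{Lor}. Cascades of this kind were recently used for the unforced Euler and Navier-Stokes equations by Choi~\cite{Choi} and by Hou, Qin, Song and Zhang~\cite{HQSZ1,HQSZ2}; see also Coiculescu~\cite{Coi}. A direct analogue for~\eqref{VP} meets an obstacle: since \(f\) is bounded, a small region of phase space carries too little mass to have a fast instability of its own. We therefore use two kinds of particles at each scale. A \emph{beam} of fast particles creates a strong field, and a \emph{packet} of slow particles carries the perturbation.

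The beam crosses a ball of radius \(e^{-CN}\) so quickly that it is barely deflected. Its density there can thus be designed in advance, and it can be as large as \(\Theta(N)\) because the velocities fill a large set. With a cross section modelled on the example of Bahouri and Chemin~\cite{BC}, the field has a gradient of size \(N\Theta(N)\) near the center. Such a gradient multiplies displacements by \(e^{N}\) in time \(\sqrt{N/\Theta(N)}\). These times are summable along \(N=16^n\) exactly when~\eqref{osgood} fails.

A hyperbolic point is not enough, since it retains only a fraction \(1/\Lambda\) of a packet while multiplying displacements by \(\Lambda\). We therefore fold the packet as we stretch it. The large gradient is used to simulate a very long free flight, and the flights alternate with weak pulses of a spatially periodic force. The result is a version of the classical sawtooth map. The packet stays small, and most of its particles have the same, strongly expanding, linearized dynamics. A small translation of the packet is thus turned into a much larger one. The resulting dipole field translates the next packet, and the process repeats.

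The alternation of flights and pulses resembles a chain of plasma echoes~\cite{Bed}. The use of auxiliary particles to produce a desired field is familiar from control theory~\cite{Gla}.

\section{The reference solution and preliminary estimates}

We fix \(\kappa\) and \(\Theta\) as in Theorem~\ref{thm:main}, and we may assume \(T\geq1\). The construction uses a large numerical integer \(a\) and scales indexed by \(n_0\leq n\leq\bar n\). The index \(n_0\) is large in terms of \(a,\Theta,T\), and \(\bar n\) will tend to infinity. The constants in \(\lesssim\), \(\sim\) and \(O(\cdot)\) may depend on \(a,\Theta,T\), but not on \(n,n_0,\bar n\). We write \(y=(y_1,y_\perp)\) for points of \(\R^3\). \emph{Symmetric} means invariant, or equivariant, under the orthogonal maps that fix \(e_1\).

\subsection{The Coulomb kernel}
We use the standard bound
\begin{equation}\label{eq:sup}
\|K*\rho\|_{L^\infty}\lesssim\|\rho\|_{L^1}^{1/3}\|\rho\|_{L^\infty}^{2/3}
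\end{equation}
and the following local form of the log-Lipschitz estimate.

\begin{lem}\label{lem:kernel}
Let \(\rho,\rho'\) be the images of a measure of mass \(M\) under maps \(Y,Y'\) with \(|Y-Y'|\leq d\). Suppose that \(|x-x'|\leq d\), that \(10d\leq\varrho\), and that \(\rho,\rho'\leq D\) on the ball of radius \(\varrho\) about \(x\). Then
\[
|K*\rho(x)-K*\rho'(x')|\lesssim d\Bigl(D\log\frac\varrho d+\frac M{\varrho^3}\Bigr).
\]
\end{lem}

\begin{proof}
On the set \(|x-Y|\leq4d\) we estimate the two kernels separately and obtain \(O(Dd)\). On its complement, \(|K(x-Y)-K(x'-Y')|\lesssim d|x-Y|^{-3}\). We integrate this bound separately over \(|x-Y|\leq\varrho\) and \(|x-Y|>\varrho\).
\end{proof}

\subsection{Scales and times}
Set \(N_n:=16^n\) and
\[
\tau_n:=\sum_{k\geq1}2^{-|n-k|}\Bigl(\sqrt{N_k/\Theta(N_k)}+k^{-2}\Bigr),
\qquad
\Theta_n:=N_n\tau_n^{-2}.
\]
Since \(\Theta\) is monotone and violates~\eqref{osgood}, we have \(\sum\tau_n<\infty\). Moreover \(\tau_n\geq n^{-2}\) and \(\frac12\leq\tau_{n+1}/\tau_n\leq2\), so that
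\begin{equation}\label{eq:Thetan}
4\leq\Theta_{n+1}/\Theta_n\leq64,
\qquad
N_n\lesssim\Theta_n\leq\min\{\Theta(N_n),n^4N_n\}.
\end{equation}
With a small numerical constant \(c_0\), chosen below, we define
\begin{gather*}
\lambda_n:=e^{-N_n},\qquad \ell_n:=\lambda_n^a,\qquad\eps_n:=\ell_n^{100},\qquad r_n:=\lambda_n^2\eps_n,\\
A_n:=(c_0N_n\Theta_n)^{1/2},\qquad R_n:=(n^2\Theta_n)^{1/3}.
\end{gather*}
The \(n\)-th beam will have radius about \(\eps_n\) and speed about \(R_n\). The \(n\)-th packet will have length about \(r_n\) and lie at distance about \(\ell_n\) from the smaller ones. Note that \(\lambda_{n+1}=\lambda_n^{16}\), and likewise for \(\ell_n\) and \(\eps_n\). We drop the index \(n\) when it is fixed.

For fixed \(n\), we write \(X\lessapprox Y\) if \(X\leq\lambda_n^{-C}Y\) for a numerical constant \(C\) that does \emph{not} depend on \(a\), and \(X\approx Y\) if this holds in both directions. Since \(n_0\) is large, this notation absorbs the constants in \(\lesssim\), all fixed powers of \(N_n\), and any factor \(e^{o(N_n)}\). It is used finitely many times, and we choose \(a\) so large that each time
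\begin{equation}\label{eq:absorb}
X\lessapprox Y\quad\text{implies}\quad X\leq\ell_n^{-1/1000}Y.
\end{equation}

We next define a positive \(C^1\) function \(\sigma=\sigma_n\) on a time interval that we call a \emph{period}. A period begins with a \emph{pulse} of length \(1/A\), on which \(\sigma=1\). It continues with a \emph{flight} of length \(2(L+\phi)/A\), where \(\phi=\arctan(\tanh L)\). Measuring time from the middle of the flight, we set
\[
\sigma(t):=
\begin{cases}
\cos\phi\,\cosh(At)/\cosh L,& A|t|\leq L,\\
\cos(L+\phi-A|t|),& L\leq A|t|\leq L+\phi.
\end{cases}
\]
Then \(\sigma=1\) and \(\dot\sigma=0\) at both ends, and \(\ddot\sigma/\sigma\) equals \(A^2\) in the first range and \(-A^2\) in the second. We choose \(L\) so that
\begin{equation}\label{eq:flight}
\int_{\text{flight}}\sigma^{-2}\,dt=\lambda^{-3}.
\end{equation}
This gives \(e^{2L}\sim A\lambda^{-3}\). Hence \(\lambda^2\leq\sigma\leq1\), and a period has length \(O(N/A)=O(\tau_n)\). We will use the classical lens transformation: for a scalar function \(x(t)\),
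\begin{equation}\label{eq:lens}
\mathsf y:=\frac x\sigma,\quad \mathsf p:=\sigma\dot x-\dot\sigma x
\qquad\text{satisfy}\qquad
\dot{\mathsf y}=\frac{\mathsf p}{\sigma^{2}},\quad
\dot{\mathsf p}=\sigma\Bigl(\ddot x-\frac{\ddot\sigma}\sigma x\Bigr).
\end{equation}

The \(n\)-th \emph{stage} is an interval \(I_n=[t_n,t_n^+]\) made of \(J:=11847a\) consecutive periods. This value of \(J\) is chosen so that
\begin{equation}\label{eq:J}
\lambda^{-J}=\ell^3\eps^{3/2-120}.
\end{equation}
We denote by \(\Pi_n\subset I_n\) the union of the pulses. The stages are placed by setting
\[
t_n:=\sum_{k\geq n}\bigl(2\tau_k+|I_{k+1}|\bigr),
\qquad
T_n:=t_n^++\tau_{n-1},
\qquad
T_*:=t_{n_0-1}\leq\tfrac12.
\]
Thus \(I_{n-1}\) follows \(I_n\) after a gap of length \(2\tau_{n-1}\), with midpoint \(T_n\). Finally, we let \(W_n(t):=\lambda_n^{-j(t)}\), where \(j\) is continuous, vanishes before \(I_n\), is affine on \(I_n\), and equals \(J\) after \(I_n\).

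\subsection{Beams and packets}
Let \(\chi\) be smooth and nonincreasing, with \(\chi=1\) on \((-\infty,1]\) and \(\chi=0\) on \([2,\infty)\). For \(w\neq0\) we write \(\omega=w/|w|\), and we denote by \(\pi_\omega\) the orthogonal projection onto \(\omega^\perp\). The velocities of the \(n\)-th beam are taken in
\[
\mathcal V_n:=\Bigl\{w:\ R_n\leq|w|\leq2R_n,\ \frac1{2n+1}\leq\omega_1\leq\frac1{2n}\Bigr\}.
\]
This set and its \(O(1)\)-neighborhoods have volume comparable to \(\Theta_n\). We fix a smooth symmetric probability density \(\psi\) supported in \(\mathcal V_n\), with \(\psi\lesssim1/\Theta_n\) and \(|\nabla\psi|\leq1\).

Let \(g\) be a smooth, odd, \(1\)-periodic function with \(g(x)=x\) for \(|x|\leq\frac12-\lambda\) and \(|g^{(k)}|\lesssim\lambda^{-k}\) for \(k=0,1,2\). Define \(G\) by \(G(0)=0\) and \(G'(x)=A\lambda^3r\,g(x/\lambda r)\). Then \(G\) is periodic, \(|G''|\lesssim A\lambda\), and \(G''=A\lambda^2\) wherever \(g'=1\). For \(w\in\mathcal V_n\), \(z\in\omega^\perp\) and \(t\in I_n\), set
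\begin{gather*}
Q_\omega(z):=\frac{(z\cdot\pi_\omega e_1)^2}{|\pi_\omega e_1|^2}-\frac{|z|^2}2,
\qquad
k_\omega:=\frac{\pi_\omega e_1}{|\pi_\omega e_1|^2},\\
\varphi(t,\omega,z):=\Bigl(b(t)Q_\omega(z)+\mathbf 1_{\Pi_n}(t)G(z\cdot k_\omega)\Bigr)\,\chi\Bigl(2+\frac1N\log\frac{|z|}\eps\Bigr).
\end{gather*}
The last factor equals \(1\) for \(|z|\leq\lambda\eps\) and vanishes for \(|z|\geq\eps\). The coefficient \(b\) is
\begin{equation}\label{eq:b}
b(t):=\frac1\alpha\Bigl(\frac{\ddot\sigma}\sigma-\tilde h(t)\Bigr)-\frac{\kappa\Theta_n}2,
\qquad
\alpha:=\int(1-\omega_1^2)\psi\,dw\geq\frac12,
\end{equation}
where \(\tilde h\), with \(|\tilde h|\leq1\), will compensate for the other scales. The cross section of the beam is
\[
U(t,\omega,z):=\Theta_n\chi(|z|/\eps)+\kappa\Delta_z\varphi(t,\omega,z).
\]
Since \(Q_\omega\) is harmonic on \(\omega^\perp\), the first part of \(\varphi\) has Laplacian at most \(C|b|/N\), with \(C\) numerical. The second part has Laplacian \(O(A\lambda)\). As \(|b|\leq3A^2=3c_0N\Theta_n\), we can fix \(c_0\) so that
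\begin{equation}\label{eq:U}
0\leq U\leq2\Theta_n.
\end{equation}

Now let \(E\) be any continuous symmetric field on \([0,T]\times\R^3\) that is uniformly log-Lipschitz in space and satisfies \(|E|\leq T^{-2}\). Its characteristics, the solutions of \(\ddot X=E(t,X)\), define a measure preserving flow on \(\R^6\), along which velocities change by at most \(1\). Let \(c_n(t)\) be the characteristic starting at rest from \(\ell_ne_1\). It remains on the axis \(\R e_1\). We use the relative coordinates \(y=x-c_n(t)\) and \(w=v-\dot c_n(t)\), and we let \(\tilde h(t)\) be the point of \([-1,1]\) closest to
\begin{equation}\label{eq:htilde}
\eps^{-1/3}\bigl(E_1(t,c_n+\eps^{1/3}e_1)-E_1(t,c_n)\bigr).
\end{equation}

The \emph{beam} \(B_n\) is the solution of the linear transport equation whose value along a characteristic \((y(\cdot),w(\cdot))\) is the constant
\begin{equation}\label{eq:beam}
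\int_{I_n}S(s,y(s),w(s))\,ds,
\qquad
S(s,y,w):=\psi(w)\,U(s,\omega,\pi_\omega y)\,\frac{|w|}\eps\Bigl|\chi'\Bigl(\frac{y\cdot\omega}\eps\Bigr)\Bigr|.
\end{equation}
By a \emph{particle} we mean a characteristic along which the solution is positive. Every particle of \(B_n\) has a \emph{crossing time} \(s\in I_n\), at which \(|y(s)|\leq3\eps\) and \(w(s)\in\mathcal V_n\). Hence
\begin{equation}\label{eq:line}
y(t)=(t-s)w(s)+O(\eps+|t-s|),
\qquad
w(t)=w(s)+O(1).
\end{equation}
It spends time \(O(\eps/R)\) in the support of \(S\), so the quantity in~\eqref{eq:beam} is \(O(1)\).

The \emph{packet} \(P_n\) is defined using the box
\[
\mathcal Q:=\{|y_1|\leq r,\ |y_\perp|\leq\lambda^3r,\ |w_1|\leq\lambda^3r,\ |w_\perp|\leq\lambda^3r\}.
\]
Let \(\gamma:\R\to[0,1]\) be continuous, with \(\gamma(x)=1\) if \(\dist(x,\Z)\leq\frac12-4\lambda\) and \(\gamma(x)=0\) if \(\dist(x,\Z)\geq\frac12-3\lambda\). If \(s_1,\dots,s_J\) are the starting times of the pulses, the value of \(P_n\) along a characteristic is
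\begin{equation}\label{eq:packet}
\mathbf 1_{\mathcal Q}\bigl(y(t_n),w(t_n)\bigr)\prod_{j=1}^J\gamma\Bigl(\frac{y_1(s_j)}{\lambda r}\Bigr).
\end{equation}
We call \(B_n+P_n\) the \(n\)-th \emph{cluster}, and we denote its density, field and mass by \(\rho_n\), \(E^n\) and \(M_n\). The bounds on the velocity supports, Liouville's theorem and~\eqref{eq:sup} give
\begin{equation}\label{eq:basic}
\|\rho_n\|_{L^\infty}\lesssim\Theta_n,
\qquad
M_n\lessapprox\eps_n^2,
\qquad
\|E^n\|_{L^\infty}\lessapprox\eps_n^{2/3}.
\end{equation}

\begin{lem}\label{lem:fixed}
There is a field \(E\) as above such that \(E=\sum_{n=n_0}^{\bar n}E^n\).
\end{lem}

\begin{proof}
By~\eqref{eq:basic} and Lemma~\ref{lem:kernel}, the sum is symmetric, is bounded by \(T^{-2}\), and has log-Lipschitz constant at most some \(C_{\bar n}\) independent of \(E\). These conditions define a closed convex set of bounded continuous fields, which \(E\mapsto\sum E^n\) maps into itself. The clusters are supported in a fixed compact subset of \(\R^6\). Hence their fields decay uniformly at infinity and, by Lemma~\ref{lem:kernel}, are equicontinuous in time as well. The image is therefore relatively compact.

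The flow, \(c_n\) and \(\tilde h\) depend continuously on \(E\). By~\eqref{eq:beam} and~\eqref{eq:packet}, so do the clusters in the weak topology. Thus the map is continuous, and Schauder's theorem applies.
\end{proof}

From now on \(E\) is this field. Then \(f:=\sum_n(B_n+P_n)\) solves~\eqref{VP}, and we call it the \emph{reference solution}. In the rest of this section \(t\in[0,T_*]\).

\subsection{Geometry of the clusters}
We write \(j\wedge k=\min\{j,k\}\).

\begin{lem}\label{lem:geometry}
The reference solution has the following properties.
\begin{enumerate}
\item[(i)] For \(j\neq k\) we have \(|c_j-c_k|\sim\ell_{j\wedge k}\). The particles of \(P_n\) satisfy \(|y|+|w|\leq\eps_n^{1/2}\).
\item[(ii)] Let \(j\neq k\). Let \(X\) be \(c_j\) or a particle of the \(j\)-th cluster, and let \(Y\) be a particle of the \(k\)-th cluster. Then \(|X-Y|\gtrsim\ell_{j\wedge k}\). If one of the two belongs to a beam, then
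\begin{equation}\label{eq:flyby}
\int_0^{T_*}|X-Y|^{-3}\,dt\lesssim\ell_{j\wedge k}^{-2}.
\end{equation}
\item[(iii)] If \(\dist(t,I_n)\geq\tau_n/4\), the particles of \(B_n\) satisfy \(|y(t)|\geq1\). Whenever a particle of \(B_n\) has \(|y|\geq\eps_n^{1/2}\), its velocity \(w\) is within \(O(1)\) of the line \(\R y\). In particular, the density of \(B_n\) is \(O(R_n)\) in that region.
\end{enumerate}
\end{lem}

\begin{proof}
Part (iii) follows from~\eqref{eq:line}. Indeed \(R_n\tau_n\to\infty\), and if \(|y|\geq\eps^{1/2}\) then \(|t-s|\geq\eps\), so that \(w=y/(t-s)+O(1)\). The velocities in \(\mathcal V_j\) are transversal to the axis, so~\eqref{eq:line} also gives
\begin{equation}\label{eq:axis}
|X(t)-x|\geq c\bigl(|x-c_j(t)|+|t-s|\bigr)-C\eps_j
\qquad\text{for every }x\in\R e_1,
\end{equation}
for each particle \(X\) of \(B_j\) with crossing time \(s\).

Let \(c_\infty\) be the characteristic starting at rest from the origin. We prove by increasing induction on \(n\) that \(|c_n-c_\infty-\ell_ne_1|\leq\ell_n/10\) and that \(P_n\) satisfies the bound in (i). By the inductive assumption and~\eqref{eq:axis}, each cluster \(j<n\) is at distance \(\gtrsim\ell_j\) from the ball of radius \(2\ell_n\) about \(c_\infty\). On this ball the field \(\sum_{j<n}E^j\) therefore has Lipschitz constant at most \(C\sum_jM_j\ell_j^{-3}\leq\frac1{100}\). The remaining field is \(\lessapprox\eps_n^{2/3}\) by~\eqref{eq:basic}. Gronwall's inequality, started at time \(0\) for \(c_n-c_\infty\) and at time \(t_n\) for the packet, closes the induction. This proves (i).

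Part (ii) follows from (i) and~\eqref{eq:axis}, except when both particles belong to beams. In that case \(X(t)=(t-s)w+O(1)\) and \(Y(t)=(t-s')w'+O(1)\), with \(w\in\mathcal V_j\) and \(w'\in\mathcal V_k\). Because of the gaps between stages, we may assume \(|t-s|\gtrsim\tau_j\), after exchanging \(j\) and \(k\) if necessary. The lines \(\R w\) and \(\R w'\) make an angle \(\gtrsim j^{-2}\). Hence \(|X-Y|\geq cR_j\tau_jj^{-2}-C\geq1\).
\end{proof}

The clusters thus have disjoint supports, and \(\|f\|_{L^\infty}\lesssim1\). Moreover, \(E-E^n\) is a harmonic gradient in a ball of radius \(c\ell_n\) about \(c_n\). In this ball its first and second derivatives are bounded by \(C\sum_kM_k\ell_k^{-4}\leq1\). By symmetry,
\begin{equation}\label{eq:tidal}
\nabla(E-E^n)(t,c_n(t))=h_n(t)\diag\bigl(1,-\tfrac12,-\tfrac12\bigr),
\qquad|h_n|\leq1.
\end{equation}
Differentiating along characteristics gives \(|\dot h_n|\leq C\sum_kM_kR_k\ell_k^{-4}\leq1\). By~\eqref{eq:htilde} and~\eqref{eq:basic},
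\begin{equation}\label{eq:hh}
|\tilde h-h_n|\lessapprox\eps^{1/3}.
\end{equation}

\subsection{The field near a center}
For \(t\in I_n\) we define the model force
\[
F(t,y):=\Bigl(\frac{\ddot\sigma}\sigma y_1,\ \frac12\Bigl(\kappa\Theta_n-\frac{\ddot\sigma}\sigma\Bigr)y_\perp\Bigr)
+\mathbf 1_{\Pi_n}(t)\int G'(y\cdot k_\omega)\,k_\omega\,\psi\,dw.
\]
For \(t\notin I_n\) we set \(F(t,y):=h_n(t)(y_1,-y_\perp/2)\). In both cases \(F(t,0)=0\).

\begin{lem}\label{lem:field}
Write \(E(t,c_n+y)-E(t,c_n)=F(t,y)+\mathcal R(t,y)\). There is a function \(\eta\geq0\) with \(\int_0^{T_*}\eta\,dt\lessapprox\eps^{1/3}\) such that
\[
|\mathcal R(t,y)-\mathcal R(t,y')|\leq\eta(t)\bigl(|y-y'|+\eps^{130}\bigr)
\qquad\text{for }|y|,|y'|\leq\lambda\eps.
\]
\end{lem}

\begin{proof}
Set \(\bar\rho(t,y):=\int U(t,\omega,\pi_\omega y)\psi\,dw\) for \(t\in I_n\), and \(\bar\rho:=0\) otherwise. Integrating \(K\) along a line gives the planar Coulomb kernel. Hence, for \(t\in I_n\) and \(|y|\leq\lambda\eps\),
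\[
\kappa K*\bar\rho(y)=\int\Bigl(\frac{\kappa\Theta_n}2\pi_\omega y+\nabla_z\varphi(t,\omega,\pi_\omega y)\Bigr)\psi\,dw.
\]
The part containing \(G\) is the last term of \(F\). The rest is linear and symmetric, with trace \(\kappa\Theta_n\). Its first diagonal entry is \(\alpha(\kappa\Theta_n/2+b)=\ddot\sigma/\sigma-\tilde h\), by~\eqref{eq:b}. By~\eqref{eq:tidal} and~\eqref{eq:hh}, the sum of \(\kappa K*\bar\rho\) and \(E-E^n\) therefore differs from \(F\) by a function with Lipschitz constant \(\lessapprox\eps^{1/3}\). This also holds for \(t\notin I_n\). It remains to estimate the field of \(\rho_n-\bar\rho\).

The region \(|y|\geq\eps^{1/2}\) contributes a Lipschitz constant bounded by
\[
C\int_{|y|\geq\eps^{1/2}}(\rho_n+\bar\rho)|y|^{-3}\,dy\lesssim M_n\eps^{-3/2}+\Theta_n\eps\lessapprox\eps^{1/2}.
\]
Call \(t\) exceptional if it is within \(\eps^{1/2}\) of an endpoint of \(I_n\) or of a discontinuity of \(\ddot\sigma\). The exceptional times have measure \(O(\eps^{1/2})\). We claim that at all other times
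\begin{equation}\label{eq:densityerror}
|\rho_n-\bar\rho|\lessapprox\eps^{1/3}\qquad\text{on }\{|y|\leq\eps^{1/2}\}.
\end{equation}

The packet has density \(O(\eps^{3/2})\) by Lemma~\ref{lem:geometry}(i). For the beam, consider a characteristic that passes at time \(t\) through \((y,w)\), with \(|y|\leq\eps^{1/2}\) and \(\dist(w,\mathcal V_n)\leq2\). Only times \(|s-t|\lesssim\eps^{1/2}/R\) contribute to~\eqref{eq:beam}. At these times \(|y(s)|\lesssim\eps^{1/2}\), and the relative acceleration is \(O(\eps^{1/2})\) by~\eqref{eq:basic} and the Lipschitz bound on \(E-E^n\). Thus
\[
|y(s)-y-(s-t)w|\lesssim\eps^{3/2},
\qquad
|w(s)-w|\lesssim\eps.
\]
We have \(|\nabla_yS|\lessapprox\eps^{-2}\) and \(|\nabla_wS|\lessapprox\eps^{-1}\). For non-exceptional \(t\in I_n\), \eqref{eq:hh} and \(|\dot h_n|\leq1\) also give \(|S(s,\cdot)-S(t,\cdot)|\lessapprox\eps^{-2/3}\). Both the true and the straight trajectory spend time \(O(\eps)\) in the support of \(S\). The value of the beam is therefore
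\[
\int_\R S(t,y+sw,w)\,ds=\psi(w)U(t,\omega,\pi_\omega y),
\]
up to an error \(\lessapprox\eps^{1/3}\). For non-exceptional \(t\notin I_n\) it is zero. Integrating in \(w\) proves~\eqref{eq:densityerror}.

At exceptional times we use \(|\rho_n-\bar\rho|\lessapprox1\). We conclude by applying Lemma~\ref{lem:kernel}, with \(Y=Y'\) and \(d=|y-y'|+\eps^{130}\), to the positive and negative parts of \(\rho_n-\bar\rho\) on \(\{|y|\leq\eps^{1/2}\}\).
\end{proof}

Note that \(k_\omega\cdot e_1=1\) and \(\int k_\omega\psi\,dw=e_1\). Consider a point at which \(G''(y\cdot k_\omega)=A\lambda^2\) for all \(w\in\mathcal V_n\), or any point if \(t\notin\Pi_n\). There \(\nabla F(t,y)\) is a matrix \(\mathbf H_n(t)=\diag(H_n,H_n^\perp,H_n^\perp)\) that does not depend on \(y\). Outside \(I_n\) it is the matrix in~\eqref{eq:tidal}, and on \(I_n\)
\begin{equation}\label{eq:H}
H_n=\frac{\ddot\sigma}\sigma+A\lambda^2\mathbf 1_{\Pi_n},
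\qquad
H_n^\perp=-\frac{\ddot\sigma}{2\sigma}+O(\Theta_n).
\end{equation}

\begin{lem}\label{lem:propagator}
For \(s\leq t\), the map \((x,\dot x)(s)\mapsto(x,\dot x)(t)\) defined by \(\ddot x=\mathbf H_nx\) has norm \(\lessapprox W_n(t)/W_n(s)\). Its transversal part has norm \(O(A)\).
\end{lem}

\begin{proof}
Outside \(I_n\) the coefficients are bounded. On \(I_n\), the quantity \((A^2|x_\perp|^2/2+|\dot x_\perp|^2)^{1/2}\) grows at an exponential rate at most \(C|H_n^\perp+A^2/2|/A\). By~\eqref{eq:H}, the integral of this rate over a period is \(O(1+N\Theta_n/A^2)=O(1)\). This proves the second claim.

For the first component, \eqref{eq:lens} gives \(\dot{\mathsf y}=\mathsf p/\sigma^2\) and \(\dot{\mathsf p}=A\lambda^2\mathbf 1_{\Pi_n}\mathsf y\). In the variables \((\mathsf y,\lambda^{-3}\mathsf p)\), any part of a flight has norm \(O(1)\) by~\eqref{eq:flight}, and any part of a pulse has norm \(O(\lambda^{-1})\). The changes of variables at times \(s\) and \(t\), and the two incomplete periods, cost a fixed power of \(\lambda^{-1}\).
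\end{proof}

The next lemma says that the packet stays small and has large mass, although its linearized dynamics is expanding.

\begin{lem}\label{lem:packet}
The mass \(m_n\) of \(P_n\) satisfies \(m_n\approx\eps^6\). Its particles satisfy \(|y|\lesssim r\) and \(|w|\lesssim Ar\). Moreover, \(\nabla F(t,\cdot)=\mathbf H_n(t)\) within distance \(\lambda^3r\) of each of them.
\end{lem}

\begin{proof}
Consider any characteristic that lies in \(\mathcal Q\) at time \(t_n\). As long as \(|y|\leq\lambda\eps\), we have \(\ddot y=F+\mathcal R\) with \(\int|\mathcal R|\,dt\lessapprox\eps^{4/3}\), which is smaller than \(\lambda^{10}r\).

We apply~\eqref{eq:lens} to \(y_1\). Each pulse changes \(\mathsf p\) by \(O(\|G'\|_\infty/A)=O(\lambda^3r)\). Thus \(|\mathsf p|\lesssim\lambda^3r\) on \(I_n\), and \(|\mathsf y|\lesssim r\) by~\eqref{eq:flight}. The transversal part of the last term of \(F\) vanishes on the axis, so it is \(O(A\lambda|y_\perp|)\). The transversal estimate in the proof of Lemma~\ref{lem:propagator} then gives \(|y_\perp|+|w_\perp|\lesssim A\lambda^3r\) on \(I_n\). Outside \(I_n\) we have \(|F|\leq|y|\). The bounds on \(|y|\) and \(|w|\) follow, and in particular the characteristic never leaves \(\{|y|\leq\lambda\eps\}\).

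At time \(s_j\) we have \(w_1=\mathsf p\). The characteristics with \(\gamma(y_1(s_j)/\lambda r)\neq1\) therefore lie at that time in a set of measure
\[
O\bigl(\lambda r\cdot\lambda^3r\cdot(A\lambda^3r)^4\bigr)=O(\lambda A^4|\mathcal Q|).
\]
Since the flow preserves measure, \(|\mathcal Q|/2\leq m_n\leq|\mathcal Q|\), and \(|\mathcal Q|\approx\eps^6\).

Finally, during a pulse \(y_1\) changes by \(O(\lambda^3r)\), and \(|y\cdot k_\omega-y_1|\lesssim A\lambda^3r\). Both quantities are much smaller than the margin \(\lambda^2r\) left by \(\gamma\). This proves the last claim.
\end{proof}

\subsection{The linear cascade}
We now describe the perturbation to leading order. The function \(\xi_n\) will be the displacement of \(P_n\), and \(q_n\) the force that causes it.

\begin{lem}\label{lem:linear}
Let \(\delta>0\), and let \(\ddot\xi=H_n\xi+q\) on \([0,T_*]\) with \(\xi(0)=0\). Assume either that \(q=0\) and \(\dot\xi(0)=\delta\), or that
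\begin{equation}\label{eq:input}
\dot\xi(0)=0,\qquad0\leq q\leq\delta,\qquad q\geq\delta/N_n\ \text{ on }[T_{n+1},t_n].
\end{equation}
Then \(\xi\geq0\) and \(|\xi|+|\dot\xi|\lessapprox\delta W_n\). Moreover, \(\Delta:=\max\xi\) satisfies \(\Delta\approx\lambda^{-J}\delta\), and \(\xi\gtrsim\tau_n\Delta\) on \([T_n,T_*]\).
\end{lem}

\begin{proof}
The upper bounds follow from Lemma~\ref{lem:propagator}. Outside \(I_n\) we have \(|H_n|\leq1\), on intervals of length at most \(\frac12\). There, the homogeneous solution with data \((1,0)\) is comparable to \(1\). The one with data \((0,1)\) is comparable to the elapsed time and has positive derivative. It follows that \(\xi\) is nonnegative and nondecreasing on \([0,t_n]\), with \(\xi(t_n)\gtrsim\tau_n^2\delta/N_n\).

On \(I_n\) the variables~\eqref{eq:lens} satisfy \(\dot{\mathsf y}=\mathsf p/\sigma^2\) and \(\dot{\mathsf p}=A\lambda^2\mathbf 1_{\Pi_n}\mathsf y+\sigma q\). Both are thus nonnegative and nondecreasing. After the \(j\)-th pulse we have \(\mathsf p\geq\lambda^2\mathsf y(s_j)\), so by~\eqref{eq:flight} each period multiplies \(\mathsf y\) by at least \(\lambda^{-1}\). Hence \(\xi(t_n^+)\geq\lambda^{-J}\xi(t_n)\geq\delta\) and \(\dot\xi(t_n^+)\geq0\). Since \(\sigma\leq1\), we also have \(\xi\leq\xi(t_n^+)\) on \([0,t_n^+]\).

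After \(t_n^+\), the description of the homogeneous solutions gives \(\xi\geq0\) and \(\Delta\lesssim\xi(t_n^+)+\dot\xi(t_n^+)\). It also gives \(\xi(t)\gtrsim\tau_n(\xi(t_n^+)+\dot\xi(t_n^+))\) for \(t\geq T_n\).
\end{proof}

Let \(\xi_{\bar n}\) be the solution in the first case of the lemma, with \(\delta=\delta_{\bar n}\) and \(q_{\bar n}=0\). For \(n<\bar n\) we define recursively
\begin{equation}\label{eq:qn}
q_n:=\frac{m_{n+1}\,\xi_{n+1}}{2\pi|c_n-c_{n+1}|^3},
\qquad
\ddot\xi_n=H_n\xi_n+q_n,
\qquad
\xi_n(0)=\dot\xi_n(0)=0,
\end{equation}
and \(\delta_n:=\max q_n\). For every \(n\) we set \(\Delta_n:=\max\xi_n\). By Lemmas~\ref{lem:geometry}(i) and~\ref{lem:linear}, and since \(\tau_nN_n\to\infty\), each \(q_n\) with \(n<\bar n\) satisfies~\eqref{eq:input} with \(\delta=\delta_n\). Moreover \(\delta_n\approx\eps_{n+1}^6\Delta_{n+1}\ell_n^{-3}\). As \(\eps_{n+1}^{15/2}=\eps_n^{120}\), identity~\eqref{eq:J} yields
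\[
\Delta_n\eps_n^{-3/2}\approx\Delta_{n+1}\eps_{n+1}^{-3/2}.
\]
Given \(\vartheta\in[1,2]\), we choose \(\delta_{\bar n}\) so that \(\Delta_{n_0}=\vartheta\eps_{n_0}^{3/2}\). All the \(\xi_n\) are then proportional to \(\vartheta\). Since \(\prod_{k\leq n}\lambda_k\geq\lambda_n^2\), the losses in the last relation do not accumulate, and
\begin{equation}\label{eq:sizes}
\Delta_n\approx\eps_n^{3/2},
\qquad
\delta_n\approx\eps_n^{120}\ell_n^{-3}
\qquad\text{for }n_0\leq n\leq\bar n.
\end{equation}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:iff}}

We modify the initial datum of the reference solution by adding \(\kappa^{\bar n}\delta_{\bar n}e_1\) to the velocity of each particle of \(P_{\bar n}\). The argument of Lemma~\ref{lem:fixed}, now with a fixed initial datum, gives a solution \(f'\) of~\eqref{VP} on \([0,T]\) with \(|E'|\leq T^{-2}\). Its clusters again satisfy~\eqref{eq:basic}. Each particle \(Z=(X,\dot X)\) of \(f\) corresponds to a particle \(Z'=(X',\dot X')\) of \(f'\).

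The main step is to show that the difference follows the linear cascade.

\begin{prop}\label{prop:cascade}
For \(n_0\leq n\leq\bar n\) and \(t\in[0,T_n]\),
\begin{align}
|Z'-Z-\kappa^n(\xi_ne_1,\dot\xi_ne_1)|&\leq\ell_n^{1/2}\Delta_n&&\text{on }P_n,\label{eq:Pa}\\
|Z'-Z|&\leq\ell_n^{-1/100}\eps_n^4\Delta_n&&\text{on }B_n.\label{eq:Pb}
\end{align}
Moreover, \(|Z'-Z|\lessapprox\eps_n^{3/2}\) on all clusters of index at most \(n+1\).
\end{prop}

\begin{proof}
We argue by decreasing induction on \(n\). Symbols without an index, and the notation \(\lessapprox\), refer to \(n\). The index \(+\) stands for \(n+1\); when \(n=\bar n\), all terms carrying it are omitted. We call a cluster \emph{large} if its index is less than \(n\). Set
\[
u(t):=\delta W(t),
\qquad
\nu(t):=\ell^{4/5}\delta+\eps^4u(t).
\]
Both functions are nondecreasing. By~\eqref{eq:sizes} and the definition of \(\delta\),
\begin{equation}\label{eq:unu}
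\eps^{130}\leq\ell^2\nu,
\qquad
\nu\leq2\ell^{4/5}u,
\qquad
u\lessapprox\Delta\approx\eps^{3/2},
\qquad
\eps_+^6\Delta_+\approx\ell^3\delta.
\end{equation}
By~\eqref{eq:basic}, the clusters of index at least \(n+2\) generate a field smaller than \(\eps^{130}\) in both solutions. This is negligible in every estimate below, so we do not need to know where they are.

Let \(d_P(t)\) and \(d_B(t)\) be the suprema of the left-hand sides of~\eqref{eq:Pa} and~\eqref{eq:Pb}. Let \(d_P^+(t)\) and \(d_B^+(t)\) be the same quantities for \(n+1\), and let \(d_L(t)\) be the supremum of \(|Z'-Z|\) over the large clusters. These functions are continuous. We claim that on \([0,T_n]\)
\begin{equation}\label{eq:boot}
\begin{gathered}
d_P\leq u,\qquad d_B\leq\ell^{-1/100}\nu,\qquad d_L\leq\nu,\\
d_P^+\leq\ell\Delta_++u,\qquad d_B^+\leq\ell^{-1/5}\eps_+^4\Delta_++u.
\end{gathered}
\end{equation}
The left-hand sides vanish at time \(0\). It therefore suffices to assume~\eqref{eq:boot} up to some time and to improve each bound by a factor \(2\).

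\smallskip
\emph{Step 1: consequences of~\eqref{eq:boot}.}
All the displacements under consideration are \(\lessapprox\eps^{3/2}\). Hence the separations in Lemma~\ref{lem:geometry} persist for the perturbed particles of these clusters. So do the density bounds that we will take from part (iii) of that lemma: for \(B_n\) on \(\{|y|\geq2\eps^{1/2}\}\), and for the other beams when they are at distance at least \(1\) from their centers. Indeed, in these regions the direction of \(y\) changes by much less than \(1/R_{n+1}\). By Lemma~\ref{lem:packet}, the particles of \(P_n\) and \(P_+\) remain within \(\lambda\eps\) of their centers, in position and in velocity. In particular both packets have density \(O(\eps^3)\) in both solutions.

For particles \(X,Y\) in different clusters we use
\begin{equation}\label{eq:far}
|K(X'-Y')-K(X-Y)|\lesssim\frac{|X'-X|+|Y'-Y|}{|X-Y|^3}.
\end{equation}
After integration over \(Y\), the term with \(|X'-X|\) has coefficient at most \(C\sum_kM_k\ell_k^{-3}\leq1\). For the same reason, the term with \(|Y'-Y|\) is at most \(d_L\) when \(Y\) ranges over the large clusters. For a beam or a packet, let \(\mathfrak m\) denote its mass times its largest displacement. Then~\eqref{eq:basic}, \eqref{eq:unu} and~\eqref{eq:boot} give
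\begin{equation}\label{eq:dipoles}
\mathfrak m(P_n)+\mathfrak m(B_n)\lessapprox\eps\nu,
\qquad
\mathfrak m(P_+)+\mathfrak m(B_+)\lessapprox\ell^{14/5}\delta+\eps^{32}u\leq\ell^2\nu.
\end{equation}

We will also use the following form of Gronwall's inequality. Consider a family of particles, let \(d(t)=\sup|X'-X|\), and suppose that each particle satisfies
\begin{equation}\label{eq:gronwall}
|\ddot X'-\ddot X|\leq\Lambda^2d(t)+\zeta(t),
\qquad
\int_{t_0}^t\zeta\leq\Phi(t),
\end{equation}
with a common nondecreasing \(\Phi\) and with \(\Lambda^2\sim R_nN_n\). Estimating \(\Lambda d+\sup|\dot X'-\dot X|\), we obtain
\[
\sup|Z'-Z|(t)\lessapprox\sup|Z'-Z|(t_0)+\Phi(t),
\]
because \(\Lambda=o(N_n)\) by~\eqref{eq:Thetan}. The parameter \(d\) in Lemma~\ref{lem:kernel} will always be increased by \(\eps^{130}\), so that the logarithm there is \(O(N_n)\).

\smallskip
\emph{Step 2: the large clusters.}
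Their stages have not begun. By Lemma~\ref{lem:geometry}(iii), their total density is \(O(R_n)\) in both solutions. By Lemma~\ref{lem:kernel}, their own field produces the term \(\Lambda^2d\) in~\eqref{eq:gronwall}. Their distance from the clusters \(n\) and \(n+1\) is \(\gtrsim\ell_{n-1}\), and \(\ell_{n-1}^{-3}\leq\ell^{-1}\). Thus~\eqref{eq:far} and~\eqref{eq:dipoles} give \(\zeta\lessapprox\ell\nu\), and
\begin{equation}\label{eq:dL}
d_L\lessapprox\ell\nu.
\end{equation}

\smallskip
\emph{Step 3: the cluster \(n+1\).}
On \([0,T_{n+1}]\) the inductive assumption gives
\[
d_P^+\leq\ell^8\Delta_+,
\qquad
d_B^+\leq\ell^{-4/25}\eps_+^4\Delta_+.
\]
After \(T_{n+1}\), the beam \(B_+\) has density \(O(R_n)\) and is at distance \(\gtrsim1\) from \(P_+\), so~\eqref{eq:far} also applies between these two. By~\eqref{eq:dipoles}, the displacement of either one produces a force \(\lessapprox\ell^2\nu\) on the other. The displacements of the clusters of index at most \(n\) produce a force \(\lessapprox\eps\nu\ell^{-3}+d_L\lesssim\nu\). Therefore~\eqref{eq:gronwall} holds for \(B_+\) with \(t_0=T_{n+1}\) and \(\Phi\lessapprox\nu\).

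For a particle of \(P_+\) we have \(|X'-X|\lesssim\Delta_++u\). We linearize \(E-E^{n+1}\) at \(c_+\) by~\eqref{eq:tidal}, and we estimate the field of \(P_+\) by Lemma~\ref{lem:kernel} with \(D\lesssim\eps^3\). This gives
\[
|\ddot X'-\ddot X-\mathbf H_+(X'-X)|\lessapprox\eps(\Delta_++u)+\nu.
\]
Here \(|\mathbf H_+|\leq1\), and \(|\ddot\xi_+-H_+\xi_+|\leq\delta_+\leq\nu\). Subtracting the equation for \(\kappa^{n+1}\xi_+e_1\) and integrating from \(T_{n+1}\), we conclude that
\begin{equation}\label{eq:dplus}
d_P^+\lessapprox\ell^8\Delta_++\ell^{4/5}u,
\qquad
d_B^+\lessapprox\ell^{-4/25}\eps_+^4\Delta_++\ell^{4/5}u.
\end{equation}

\smallskip
\emph{Step 4: the beam \(B_n\).}
Fix one of its particles. The displacement of the large clusters produces a force at most \(\nu\). By~\eqref{eq:flyby} and~\eqref{eq:dipoles}, the displacement of the cluster \(n+1\) produces a force whose integral over \([0,t]\) is \(\lessapprox\nu(t)\).

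The packet \(P_n\) contributes \(\lessapprox\eps^3u\) to \(|\ddot X'-\ddot X|\), by Lemma~\ref{lem:kernel}. When \(|y|\geq\eps\), it contributes \(\lessapprox\eps^6u|y|^{-3}\), by~\eqref{eq:far}. By~\eqref{eq:line}, the component of \(y\) along a fixed direction increases at rate at least \(1\). The integral of this contribution over \([0,t]\) is thus \(\lessapprox\eps^4u(t)\leq\nu(t)\).

It remains to consider the field of \(B_n\) itself. When \(|y|\geq3\eps^{1/2}\), we apply Lemma~\ref{lem:kernel} with \(\varrho=\eps^{1/2}\) and \(D\lesssim R_n\). Since \(M_n\varrho^{-3}\leq1\), this gives the term \(\Lambda^2d\) in~\eqref{eq:gronwall}. The remaining times have measure \(O(\eps^{1/2})\), and at those times the same lemma with \(D\lesssim\Theta_n\) gives a contribution \(\lessapprox\ell^{-1/100}\nu\). Hence~\eqref{eq:gronwall} holds with \(t_0=0\) and \(\Phi\lessapprox\nu\), and
\begin{equation}\label{eq:dB}
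d_B\lessapprox\nu.
\end{equation}

\smallskip
\emph{Step 5: the packet \(P_n\).}
For one of its particles, set \(\mathcal D:=X'-X-\kappa^n\xi_ne_1\). We have \(|X'-X|\lessapprox u\), and hence \(|X'-X|\leq\lambda^3r\). Lemmas~\ref{lem:field} and~\ref{lem:packet} give
\[
\ddot{\mathcal D}=\mathbf H_n\mathcal D+\zeta,
\qquad
\zeta:=\mathcal R(t,X'-c_n)-\mathcal R(t,X-c_n)+(E'-E)(t,X')-\kappa^nq_ne_1.
\]
We claim that
\begin{equation}\label{eq:zeta}
\int_0^t\frac{|\zeta(s)|}{W(s)}\,ds\lessapprox\ell^{3/4}\delta.
\end{equation}
The terms with \(\mathcal R\) contribute \(\lessapprox\eps^{1/3}\delta\). We split \(E'-E\) according to its source. By Lemma~\ref{lem:kernel}, \(P_n\) gives \(\lessapprox\eps^3u\) and \(B_n\) gives \(\lessapprox\ell^{-1/100}\nu\). The large clusters give at most \(\nu\). All three are consistent with~\eqref{eq:zeta}, by~\eqref{eq:unu}. By~\eqref{eq:flyby} and~\eqref{eq:dipoles}, the beam \(B_+\) contributes \(\lessapprox\sup(\nu/W)\lesssim\ell^{4/5}\delta\) to the integral.

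The packet \(P_+\) gives the main term. Its particles satisfy \(Y'-Y=\kappa^{n+1}\xi_+e_1+O(d_P^+)\). The vectors \(X'-Y\) and \(X'-Y'\) are within \(\eps\) of \(c_n-c_+\), which is parallel to \(e_1\) and has length comparable to \(\ell\). Since \(\partial_1K(xe_1)=-e_1/(2\pi|x|^3)\), Taylor's formula and~\eqref{eq:qn} show that the contribution of \(P_+\) to \((E'-E)(t,X')\) is
\[
\kappa^nq_ne_1+O\bigl(m_+d_P^+\ell^{-3}+m_+\Delta_+\eps\ell^{-4}\bigr).
\]
By~\eqref{eq:unu} and~\eqref{eq:boot}, the error is \(\lessapprox\ell u\). This proves~\eqref{eq:zeta}. Since \(\mathcal D\) has zero initial data, Duhamel's formula and Lemma~\ref{lem:propagator} give
\begin{equation}\label{eq:dP}
d_P\lessapprox\ell^{3/4}u.
\end{equation}

\smallskip
In view of~\eqref{eq:absorb}, the estimates~\eqref{eq:dL}, \eqref{eq:dplus}, \eqref{eq:dB} and~\eqref{eq:dP} improve every bound in~\eqref{eq:boot}. They therefore hold on all of \([0,T_n]\). Since \(u\lessapprox\Delta\) and \(\nu\lessapprox\eps^4\Delta\), they imply the proposition.
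\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We first show that the two solutions separate at every scale, uniformly in \(\bar n\), and then we pass to the limit.

\begin{proof}
Fix \(n\) and consider the test function
\[
\Psi_n(x):=(x-c_n(T_n))_1\,\chi\bigl(|x-c_n(T_n)|/\eps_n\bigr).
\]
At time \(T_n\), in both solutions, the packet \(P_n\) lies in the region where the cutoff equals \(1\). By Lemma~\ref{lem:geometry} and Proposition~\ref{prop:cascade}, any other particle in the support of \(\Psi_n\) belongs to a cluster of index at least \(n+2\). These clusters have total mass less than \(\eps_n^{130}\).

Write \(m_n\xi_n(T_n)=\vartheta\mu_n\), where \(\mu_n\) does not depend on \(\vartheta\). We have \(\xi_n(T_n)\gtrsim\tau_n\Delta_n\) by Lemma~\ref{lem:linear}, and so \(\mu_n\approx\eps_n^{15/2}\) by~\eqref{eq:sizes}. Thus~\eqref{eq:Pa} gives
\begin{equation}\label{eq:separation}
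\int\Psi_n\,(\rho'-\rho)(T_n)\,dx=\kappa^n\mu_n\bigl(\vartheta+O(\ell_n^{1/4})\bigr).
\end{equation}

We now let \(\bar n\to\infty\). The solutions are uniformly bounded. For each \(n\), the \(n\)-th cluster has support in a fixed compact set and is weakly equicontinuous in time. Its field is equicontinuous by Lemma~\ref{lem:kernel}. By~\eqref{eq:basic}, the masses and the sup norms of the fields are summable in \(n\), uniformly in \(\bar n\). Along a subsequence, the reference solutions therefore converge weakly at each time, and their fields converge uniformly. The limit is a bounded solution \(f\) of~\eqref{VP}, and we let \(f_0\) be its initial datum. We may also assume that \(c_n(T_n)\) and \(\mu_n\) converge for each \(n\). The limit of \(\mu_n\) is positive.

For each \(\vartheta\in[1,2]\), the perturbed solutions converge in the same way, along a further subsequence, to a bounded solution \(f^\vartheta\). The initial data of the reference and perturbed solutions differ by at most \(2m_{\bar n}\) in \(L^1\). Hence \(f^\vartheta(0)=f_0\). Identity~\eqref{eq:separation} passes to the limit. It shows that if \(\vartheta\neq\vartheta'\), then \(f^\vartheta(T_n)\neq f^{\vartheta'}(T_n)\) for all large \(n\), and \(T_n\to0\).

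It remains to check the stated properties. Given \(p\geq N_1\), choose \(j\) with \(N_j\leq p<N_{j+1}\). By~\eqref{eq:basic} and~\eqref{eq:Thetan}, each of our solutions satisfies
\[
\|\rho(t)\|_{L^p}\lesssim\sum_n\Theta_ne^{-N_n/p}
\lesssim\Theta_j\Bigl(1+\sum_{k\geq1}64^ke^{-16^{k-1}}\Bigr)
\lesssim\Theta(p).
\]
Smaller exponents follow by interpolation with \(L^1\). In the \(n\)-th cluster the speeds are \(O(R_n)\), with \(R_n^3\leq n^6N_n\) and \(\log R_n\sim n\). The weight in~\eqref{eq:bounds} is thus at most \(e^{CN_n/n}\) on this cluster, while \(M_n\leq e^{-N_n}\). This proves~\eqref{eq:bounds}.

The field \((v,E)\) is divergence-free and grows at most linearly. By the Calder\'on-Zygmund inequality it belongs to \(L^\infty_tW^{1,p}_{\mathrm{loc}}\) for every finite \(p\). By~\cite{DL}, bounded solutions of the corresponding transport equation are renormalized and are transported by the Regular Lagrangian Flow.

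Finally, the current \(\mathsf j=\int vf\,dv\) is bounded in \(L^2\) by~\eqref{eq:bounds}, and \(\partial_tE=-\kappa\nabla\Delta^{-1}\diver\mathsf j\). The kinetic and potential energies therefore have time derivatives \(\int E\cdot\mathsf j\) and \(-\int E\cdot\mathsf j\), so their sum is conserved.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:iff}}
Necessity follows from Theorem~\ref{thm:main}. For sufficiency we follow~\cite{Mio,CISS}.

\begin{proof}
Assume~\eqref{osgood}, and consider two solutions in the stated class with the same initial datum. Their fields are bounded and Sobolev, so by~\cite{DL} the solutions are transported by their flows. Let \(d(t)\) be the essential supremum of \(|X-X'|\) over the initial points. It is finite because the fields are bounded.

We split the kernel as in Lemma~\ref{lem:kernel} and apply H\"older's inequality on each dyadic annulus. For every \(p\geq4\) this gives
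\[
|E(t,X)-E'(t,X')|\leq C\bigl(\|\rho\|_{L^p}+\|\rho'\|_{L^p}\bigr)\,d\sum_{k\geq0}(2^kd)^{-3/p}
\leq Cp\,\Theta(p)\,d^{1-3/p}.
\]
Let \(\Omega(d)\) be the infimum of the right-hand side over \(p\geq4\). This function is nondecreasing, and \(\Omega(d)\lesssim d|\log d|\Theta(|\log d|)\) for small \(d\).

Set \(D(t):=\int_0^t(t-s)\Omega(d(s))\,ds\). Then \(d\leq D\), \(\dot D\geq0\) and \(\ddot D\leq\Omega(D)\). Multiplying by \(\dot D\) and integrating, we obtain \(\dot D\leq\sqrt{2D\,\Omega(D)}\). By~\eqref{osgood}, the reciprocal of the right-hand side is not integrable at \(D=0\). Osgood's lemma gives \(D=0\), so the two solutions coincide.
\end{proof}

\end{document}
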